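# Galvin's conjecture in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galvin's conjecture in dimension $k$ says that every finite colouring of $[\mathbb R]^k$ takes at most $k!(k-1)!$ colours on some topological copy of $\mathbb Q$. For $k=2$ it is a theorem of ZFC. We show that for $k\ge3$ it follows neither from large cardinals nor from a large continuum: every model has a ccc extension, with the same continuum, in which a colouring of triples takes infinitely many colours on every copy of $\mathbb Q$. Martin's axiom refutes the conjecture for $k\geq4$. In the other direction, the conjecture holds in all dimensions if Lebesgue measure extends to all sets of reals. It is also consistent in all dimensions, relative to ZFC alone, with $2^{\aleph_0}=\aleph_{\omega+1}$, the least possible value.

## 1. Introduction

For uncountable $X\subseteq\mathbb R$, let $t_k(X)$ be the least $t$ such that every finite colouring of $[X]^k$ takes at most $t$ values on $[Y]^k$ for some $Y\subseteq X$ homeomorphic to $\mathbb Q$. Put $t_k(X)=\infty$ if there is no such $t$. Sierpiński's colouring shows that $t_k(X)\ge k!(k-1)!$; see [9, §1]. Galvin's conjecture in dimension $k$ is the statement
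$$\mathsf G_k:\qquad t_k(\mathbb R)=k!(k-1)!.$$
We write $X\not\to[\mathbb Q]^k_\omega$ if some $c:[X]^k\to\omega$ takes every value on every copy of $\mathbb Q$ in $X$. This implies $t_k(X)=\infty$. Let $\mathfrak c=2^{\aleph_0}$.

### Previous results

* Raghavan and Todorčević [9] proved $\mathsf G_2$ from a Woodin cardinal. Eisworth [3] weakened this to a Ramsey cardinal. Inamdar [4] proved in ZFC that $t_2(X)=2$ for every uncountable $X\subseteq\mathbb R$.
* Extending Baumgartner [1], Raghavan and Todorčević [10] proved $X\not\to[\mathbb Q]^k_\omega$ when $|X|\le\aleph_{k-2}$. So $\mathsf G_k$ implies $\mathfrak c\ge\aleph_{k-1}$, and the conjecture in all dimensions implies $\mathfrak c\ge\aleph_{\omega+1}$.
* From an $\omega_1$-Erdős cardinal, Shelah [11] obtained a model with positive partition relations for the continuum in all dimensions, even for uncountable $Y$. The continuum of that model is the former Erdős cardinal.

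Raghavan and Todorčević raised the question whether their large cardinal method proves $\mathsf G_k$ for all $k$ [9, §1]. They also asked which spaces have degree $k!(k-1)!$ [9, 10]. To my knowledge, the only known obstruction to $\mathsf G_k$ was a small continuum.

### New results

**Theorem A.** There is a ccc forcing of size $\mathfrak c$ which forces $\mathbb R\not\to[\mathbb Q]^k_\omega$ for every $k\ge3$.

This forcing preserves cardinals and the value of $\mathfrak c$. By the Lévy–Solovay theorem and its variants, it also preserves the usual large cardinals. So the theorems of [3, 4, 9] do not extend to triples, however large the continuum is assumed to be.

**Theorem B.** Assume Martin's axiom.

1. $X\not\to[\mathbb Q]^3_\omega$ for every $X\subseteq\mathbb R$ with $|X|<\mathfrak c$.
2. $\mathbb R\not\to[\mathbb Q]^k_\omega$ for every $k\ge4$.

A different classical axiom does imply the full conjecture.

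**Theorem C.** Suppose $X\subseteq\mathbb R$ carries a countably additive probability measure that is defined on all subsets of $X$ and vanishes on points. Then $t_k(X)=k!(k-1)!$ for all $k\ge2$. In particular, if Lebesgue measure extends to a countably additive measure on all sets of reals, then every $\mathsf G_k$ holds.

**Theorem D.** Let $k\ge2$, and let $\kappa=\beth_k^+$ in the ground model. After adding any number of Cohen reals, or any number of random reals, every $X\subseteq\mathbb R$ with $|X|\ge\kappa$ satisfies $t_k(X)=k!(k-1)!$.

**Corollary.** Assume GCH, and let $\lambda$ be a cardinal of uncountable cofinality.

1. If $k\ge3$ and $\lambda\ge\aleph_{k+1}$, then each of $\mathsf G_k$ and $\neg\mathsf G_k$ holds in a ccc extension with $\mathfrak c=\lambda$.
2. After adding $\aleph_{\omega+1}$ Cohen reals, every $\mathsf G_k$ holds and $\mathfrak c=\aleph_{\omega+1}$. By [10], this value is optimal.

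The corollary is immediate from Theorems A and D. Section 3 proves Theorems A and B. Theorems C and D both follow from a ZFC Ramsey theorem for random and generic arrays, proved in Section 4.

## 2. Preliminaries

A space is *crowded* if it is nonempty and has no isolated points. Every countable crowded metrizable space is homeomorphic to $\mathbb Q$, and every crowded set of reals has a countable crowded subset. So we may use crowded sets in place of copies of $\mathbb Q$.

**Lemma 1.** Let $Y$ be a crowded metrizable space and $r$ an ordinal-valued function on $Y$. Then either

1. $r$ is constant on a crowded subset of $Y$, or
2. there is a nonempty open $U\subseteq Y$ such that $\{x\in U:r(x)>r(z)\}$ is dense in $U$ for every $z\in U$.

*Proof.* Choose a nonempty open $U$ minimizing $\theta=\sup\{r(x)+1:x\in U\}$. Every nonempty open subset of $U$ has the same supremum. If $\theta=\eta+1$, then $U\cap r^{-1}(\eta)$ is dense in $U$, and hence crowded. If $\theta$ is a limit, (2) holds. ∎

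If $r$ is the rank function of a well-ordering, alternative (2) must hold. If $r$ has finite range, (1) must hold. We use the following three reductions without further comment.

* To prove $X\not\to[\mathbb Q]^k_\omega$, it suffices to find a colouring that takes all sufficiently large values on each crowded set. Compose it with a map $\omega\to\omega$ all of whose fibres are infinite.
* $X\not\to[\mathbb Q]^k_\omega$ implies $X\not\to[\mathbb Q]^{k+1}_\omega$. Well-order $X$, colour a set by the colour of its first $k$ elements, and use alternative (2).
* We may work in $2^\omega$ instead of $\mathbb R$. Both $\mathbb Q$ and $\mathbb R\setminus\mathbb Q$ embed in $2^\omega$, and every crowded set of reals has a crowded subset in one of them. This transfers the negative results. For the positive results, discard $X\cap\mathbb Q$.

## 3. Negative results

All our colourings are analysed by replacing one point of a finite set with a nearby point of larger rank. This idea comes from [1, 10].

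### 3.1. Well-orderings that can be guessed

The next colouring is a variant of Todorčević's three-dimensional oscillation [12].

**Proposition 2.** Let $\prec$ well-order $X\subseteq2^\omega$. Suppose there is a function $\varphi$ such that, for all $x,y\in X$, the value $\varphi(x{\restriction}n,y{\restriction}n)$ is eventually $1$ if $x\prec y$, and eventually $0$ otherwise. Then $X\not\to[\mathbb Q]^3_\omega$.

*Proof.* Say that $\{x,y\}$ *changes at* $n$ if at least one of $\varphi(x{\restriction}n,y{\restriction}n)$ and $\varphi(y{\restriction}n,x{\restriction}n)$ changes when $n$ is replaced by $n+1$. Each pair changes finitely often. For $w\in[X]^3$, let $N(w)$ be the largest number of pairwise disjoint intervals of $\omega$ in each of which all three pairs from $w$ change.

Let $Y\subseteq X$ be crowded, and take $U$ as in Lemma 1(2) for $\prec$. Given $w=\{x\prec y\prec z\}\subseteq U$, choose $m$ above all changes of pairs from $w$. Choose $x'\in U$ with $x'\succ z$ and $x'{\restriction}m=x{\restriction}m$, and put $w'=\{y,z,x'\}$.

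Below $m$, corresponding pairs from $w$ and $w'$ have the same changes. The pair $\{y,z\}$ has no change at or above $m$. So in a family of intervals witnessing $N(w')$, every interval meets $[0,m)$, and at most one is not contained in it. Hence
$$N(w)\le N(w')\le N(w)+1.$$
Both $\{x',y\}$ and $\{x',z\}$ change at or above $m$, since their guesses at level $m$ are wrong.

Repeat the operation on $w'$, using some $m'>m$ and replacing $y$ by $y'$. We get $w''=\{z,x',y'\}$. The pairs $\{x',z\}$ and $\{x',y'\}$ change in $[m,m')$, and $\{y',z\}$ changes at or above $m'$. The changes below $m$ are still those of $w$. Thus $N(w'')\ge N(w)+1$.

Iterating, we see that $N$ takes every value $\ge N(w)$ on $[U]^3$. ∎

Guessing functions are added by a version of Solovay's almost disjoint coding.

**Lemma 3.** Let $\Sigma$ be finite, $Z\subseteq\Sigma^\omega$ and $h:Z\to\omega$. There is a $\sigma$-centred forcing of size at most $|Z|+\aleph_0$ that adds $\varphi:\Sigma^{<\omega}\to\omega$ such that, for each $x\in Z$, eventually $\varphi(x{\restriction}n)=h(x)$. Only $|Z|+\aleph_0$ dense sets need to be met.

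*Proof.* A condition is a triple $(n,\varphi,F)$, where $\varphi:\Sigma^{\le n}\to\omega$, the set $F\subseteq Z$ is finite, and $\varphi(x{\restriction}n)=h(x)$ for $x\in F$. An extension $(n',\varphi',F')$ must satisfy $\varphi'\supseteq\varphi$, $F'\supseteq F$, and $\varphi'(x{\restriction}j)=h(x)$ for $x\in F$ and $n\le j\le n'$.

Finitely many conditions with the same $\varphi$ have a common extension. We can always increase $n$. We can add any $x\in Z$ to $F$ by passing to a higher level that separates the points of $F\cup\{x\}$. ∎

**Proof of Theorem B(1).** Fix a well-ordering of $X\subseteq2^\omega$. Apply Martin's axiom and Lemma 3 to its characteristic function on $X^2\subseteq(2\times2)^\omega$. Then apply Proposition 2. ∎

### 3.2. The whole real line

Proposition 2 cannot apply to $2^\omega$ itself, which has no Borel well-ordering. The following criterion combines colourings on $\aleph_1$ pieces of arbitrary size.

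**Proposition 4.** Let $r:2^\omega\to\omega_1$, and put $Z_\zeta=\{x:r(x)<\zeta\}$. Suppose that for each $\zeta<\omega_1$ there are pairwise disjoint compact sets $K^\zeta_i$ $(i<\omega)$ covering $Z_\zeta$. Write $P^\zeta_i=K^\zeta_i\cap Z_\zeta$, and assume:

1. $r$ is constant on each $P^\zeta_i$;
2. if $\eta<\zeta$ and $P^\zeta_i\subseteq Z_\eta$, then $P^\zeta_i$ meets only finitely many of the sets $K^\eta_j$;
3. $r^{-1}(\zeta)\not\to[\mathbb Q]^3_\omega$ for each $\zeta$.

Then $2^\omega\not\to[\mathbb Q]^3_\omega$.

*Proof.* We define continuous functions $\psi^\zeta_j:(2^\omega)^3\to\omega$ by recursion on $\zeta$. They determine the colours of triples with three different $r$-values by the rule
$$c(\{x,y,z\})=\psi^{r(y)}_i(x,y,z)\quad\text{if } r(x)<r(y)<r(z)\text{ and }x\in P^{r(y)}_i.\tag{3.1}$$
At stage $\zeta$, the colours of all such triples with largest $r$-value $\zeta$ are already determined. We require that
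$$\psi^\zeta_j(v,z,u)=c(\{u,v,z\})+1\tag{3.2}$$
whenever $r(z)=\zeta$, $i<j$, $u\in P^\zeta_i$, $v\in P^\zeta_j$ and $r(u)\ne r(v)$.

To see that this is possible, fix $i<j$ such that $P^\zeta_i$ and $P^\zeta_j$ are nonempty and have different $r$-values. Let $\eta$ be the larger value. By (2), the piece with the smaller value is covered by finitely many of the disjoint compact sets $K^\eta_m$. These can be separated by clopen sets. So by (3.1), the function $(u,v,z)\mapsto c(\{u,v,z\})$ on $P^\zeta_i\times P^\zeta_j\times r^{-1}(\zeta)$ extends to a continuous function $(2^\omega)^3\to\omega$. For fixed $j$, separate the finitely many sets $K^\zeta_i$ $(i<j)$ by clopen sets, and glue these extensions according to the position of $u$. Adding $1$ gives $\psi^\zeta_j$.

On triples with constant $r$-value, use the colourings from (3). Give the remaining triples colour $0$.

Let $Y$ be crowded. If $r$ is constant on a crowded subset of $Y$, then $c$ takes every value on $Y$. Otherwise take $U$ as in Lemma 1(2). It contains triples with three different $r$-values. By (1), any such triple can be written as $\{u,v,z\}$ with $r(z)=\zeta$, $u\in P^\zeta_i$, $v\in P^\zeta_j$ and $i<j$. Choose $u'\in U$ with $r(u')>\zeta$, so close to $u$ that $\psi^\zeta_j(v,z,u')=\psi^\zeta_j(v,z,u)$. By (3.1) and (3.2),
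$$c(\{v,z,u'\})=c(\{u,v,z\})+1.$$
The new triple again has three different $r$-values. So $c$ takes all sufficiently large values on $Y$. ∎

**Proof of Theorem A.** We use a finite support iteration of length $\omega_1$, with intermediate models $V_\zeta$. Let $r(x)$ be the least $\zeta$ with $x\in V_\zeta$. The sets $Z_\zeta$ and $r^{-1}(\zeta)$ belong to $V_\zeta$ and do not change afterwards.

At stage $\zeta$, we already have codes for the sets $K^\eta_i$ with $\eta<\zeta$. For $x\in Z_\eta$, let $i_\eta(x)$ be the index $i$ with $x\in K^\eta_i$. We force in three steps.

*Step 1.* Add a Hechler real. Since $\zeta$ is countable, we obtain $d:\zeta\to\omega$ that dominates each function $\zeta\to\omega$ of $V_\zeta$ with finitely many exceptions. Hence for each $x\in Z_\zeta$ there is $m(x)<\omega$ such that
$$i_\eta(x)\le\max\{d(\eta),m(x)\}\quad\text{whenever }r(x)<\eta<\zeta.\tag{3.3}$$

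*Step 2.* Let $h:Z_\zeta\to\omega$ code the pair $(r(x),m(x))$, and add $\varphi$ for $h$ by Lemma 3. Call $s\in2^{<\omega}$ a *change node* if it is empty or $\varphi(s)$ differs from the value at its immediate predecessor. For each change node $s$, put
$$K_s=\{x\in2^\omega: s\subseteq x\text{ and }\varphi(x{\restriction}n)=\varphi(s)\text{ for all }n\ge|s|\}.$$
This is the set of $x$ whose last change node is $s$. So these sets are compact and pairwise disjoint in every further extension. They cover $Z_\zeta$, and $h$ is constant on each $K_s\cap Z_\zeta$. List them as $K^\zeta_i$, adding empty sets if necessary. Condition (1) of Proposition 4 holds, and (2) follows from (3.3).

*Step 3.* Use Lemma 3 to add a guessing function for a well-ordering of $r^{-1}(\zeta)$. It remains one in the final model. There Proposition 2 gives condition (3).

Each step is $\sigma$-centred and has size at most $\mathfrak c$. So the iteration is ccc and has a dense subset of size $\mathfrak c$. Every real of the final model appears at a stage below $\omega_1$. Proposition 4 therefore applies in the final model. ∎

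### 3.3. Martin's axiom and dimension four

**Lemma 5.** Assume Martin's axiom. Let $Z\subseteq2^\omega$ have size less than $\mathfrak c$, and let $g:[Z]^3\to\omega$. There are continuous functions $\psi_e:2^\omega\to\omega$, for $e\in[Z]^2$, such that every $w\in[Z]^3$ has an element $x$ with $\psi_{w\setminus\{x\}}(x)=g(w)$.

*Proof.* Force with such families defined on finite sets $u\subseteq Z$, ordered by extension. Suppose conditions on $u$ and $u'$ agree on $[u\cap u']^2$. For each pair $e$ that meets both $u\setminus u'$ and $u'\setminus u$, choose a continuous $\psi_e$ with $\psi_e(x)=g(e\cup\{x\})$ for all $x\in(u\cup u')\setminus e$. Every new triple contains such a pair, so this gives a common extension.

There are only countably many continuous maps $2^\omega\to\omega$, so the $\Delta$-system lemma shows that the forcing is ccc. Taking $u'=\{x\}$ shows that the conditions containing $x$ are dense. Apply Martin's axiom. ∎

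**Proof of Theorem B(2).** Let $\prec$ well-order $2^\omega$ in type $\mathfrak c$. We define continuous $\Psi_w:2^\omega\to\omega$ for triples $w$, by recursion on $\max w$. At stage $z$, apply Lemma 5 to the predecessors of $z$ and the function $g(w)=\Psi_w(z)+1$, and put $\Psi_{e\cup\{z\}}=\psi_e$. Define
$$c(w\cup\{z\})=\Psi_w(z)\quad\text{for }\max w\prec z.$$
By construction, every four-element set $a$ has an element $x$ with $\Psi_{a\setminus\{x\}}(x)=c(a)+1$.

Given a crowded $Y$, take $U$ as in Lemma 1(2). If $a\subseteq U$, replace this $x$ by a sufficiently close $x'\in U$ with $x'\succ\max a$. The colour increases by exactly one. So all sufficiently large colours occur on $Y$. ∎

## 4. A Ramsey theorem for arrays

Fix $k\ge2$ and a finite number $l$ of colours.

For distinct $x,y\in2^\omega$, let $\Delta(x,y)$ be the first place where they differ. A set is *skew* if distinct splitting nodes $x{\restriction}\Delta(x,y)$ of the set have distinct lengths. The *type* of an injective $k$-tuple with skew range records two things: the lexicographic order of its entries, and the relative order of the $k-1$ values of $\Delta$ on lexicographically consecutive entries. There are $k!(k-1)!$ types.

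**Blass's theorem** [2]. If $P\subseteq2^\omega$ is perfect, then every continuous finite colouring of the lexicographically increasing $k$-tuples from $P$ depends only on the type on some skew perfect $P'\subseteq P$.

Treating all $k!$ orderings at once gives the same statement for injective $k$-tuples.

Let $\mathcal K=(2^\omega)^\omega\times l^{[\omega]^k}$. Call $((x_i),(c_a))\in\mathcal K$ *reducible* if there is an infinite $B\subseteq\omega$ such that:

* the points $x_i$ $(i\in B)$ are distinct and form a skew crowded set;
* for $a\in[B]^k$, the value $c_a$ depends only on the type of $(x_i)_{i\in a}$.

The set of reducible systems is analytic. To prove Theorems C and D, it suffices to find, for each $c:[X]^k\to l$, a sequence in $X$ whose induced system is reducible.

In this section, *small* means either meagre throughout or null throughout. "Almost all" has the corresponding meaning. We use the following standard facts about countable powers of $2^\omega$; see [6, §§8, 16, 17].

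* **(S1)** Every disjoint family of non-small Borel sets is countable.
* **(S2)** If $E\subseteq S\times T$ is Borel, then $\{s:E_s\text{ is not small}\}$ is Borel, and it is small exactly when $E$ is small.
* **(S3)** If $E\subseteq T$ is Borel and not small, almost every sequence in $T^\omega$ has infinitely many terms in $E$.

For $1\le n\le\omega$, let $\Omega_n$ be the space of arrays $z=(z_b)$, where $z_b\in2^\omega$ and $b$ ranges over the nonempty finite subsets of $n$. For nonempty finite $a\subseteq n$, let $z|a\in\Omega_{|a|}$ be $(z_b)_{b\subseteq a}$, reindexed by the increasing enumeration of $a$.

**Theorem 6.** Let $\xi:2^\omega\to2^\omega$ be Borel with small fibres, and let $\Phi:\Omega_k\to l$ be Borel. Write $x_i(z)=\xi(z_{\{i\}})$. For almost every $z\in\Omega_\omega$, the system
$$\big((x_i(z))_{i<\omega},\ (\Phi(z|a))_{a\in[\omega]^k}\big)$$
is reducible.

The proof assigns ranks to finite attempts at building $B$. If all attempts fail, we transfer the ranks to a perfect set, where Blass's theorem produces an infinite descending sequence of ordinals.

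*Proof.* Fix $p:\omega\setminus\{0\}\to\omega$ with $p(j)<j$, taking every value infinitely often. Let $\tau$ range over the finitely many maps from types to $l$. For $1\le n<\omega$, let $D^\tau_n$ be the Borel set of $w\in\Omega_n$ such that:

* the points $x_i(w)$ $(i<n)$ are distinct and form a skew set;
* $\Delta(x_j(w),x_{p(j)}(w))\ge j$ for $0<j<n$;
* $\Phi(w|a)=\tau\big(\text{type of }(x_i(w))_{i\in a}\big)$ for all $a\in[n]^k$.

If $w\in D^\tau_{n+1}$, then $w|n\in D^\tau_n$.

Regard $\Omega_{n+1}$ as the product of $\Omega_n$ with the remaining coordinates. Define Borel sets $D^{\tau,\eta}_n$ for $\eta<\omega_1$. Start with $D^{\tau,0}_n=D^\tau_n$, take intersections at limits, and put
$$D^{\tau,\eta+1}_n=\{w\in D^{\tau,\eta}_n:\ (D^{\tau,\eta}_{n+1})_w\text{ is not small}\}.$$
By (S1), there is $\theta<\omega_1$ such that $D^{\tau,\theta}_n\setminus D^{\tau,\theta+1}_n$ is small for all $n$ and $\tau$.

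**Case 1: $D^{\tau,\theta}_1$ is not small for some $\tau$.**

Almost every $z\in\Omega_\omega$ has the following two properties.

* There is $m$ with $z|\{m\}\in D^{\tau,\theta}_1$.
* Whenever $z|a\in D^{\tau,\theta}_{|a|}$, there is $m>\max a$ with $z|(a\cup\{m\})\in D^{\tau,\theta}_{|a|+1}$.

The first follows from (S3). For the second, fix $a$. By the choice of $\theta$, the section of $D^{\tau,\theta}_{|a|+1}$ over almost every point of $D^{\tau,\theta}_{|a|}$ is not small. The blocks $(z_{b\cup\{m\}})_{b\subseteq a}$, for different $m>\max a$, use disjoint sets of coordinates. So (S2) and (S3) apply.

For such $z$, choose $b_0<b_1<\cdots$ recursively with $z|\{b_0,\dots,b_{n-1}\}\in D^{\tau,\theta}_n$ for all $n$. Then $B=\{b_j:j<\omega\}$ witnesses reducibility. The condition involving $p$ makes the set of points crowded.

**Case 2: $D^{\tau,\theta}_1$ is small for every $\tau$.** We derive a contradiction in three steps.

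*Step 1: ranks.* For $w\in D^\tau_n$, let $\rho_\tau(w)$ be the largest $\eta\le\theta$ with $w\in D^{\tau,\eta}_n$. For other $w\in\Omega_n$, put $\rho_\tau(w)=-1$.

By (S2), applied to countably many sets, almost every $w\in D^\tau_{n+1}$ has the following property: for $\eta=\rho_\tau(w)$, the section of $D^{\tau,\eta}_{n+1}$ over $w|n$ is not small. The sections at all earlier stages are then also not small, so $w|n\in D^{\tau,\eta+1}_n$. Thus
$$\rho_\tau(w|n)\ge\min\{\rho_\tau(w)+1,\theta\}.$$
By induction on $n$, starting from the case assumption, $\rho_\tau<\theta$ almost everywhere on $\Omega_n$. Therefore almost every $w\in\Omega_{n+1}$ satisfies
$$\text{for all }\tau,\qquad w\in D^\tau_{n+1}\ \Longrightarrow\ \rho_\tau(w)<\rho_\tau(w|n).\tag{4.1}$$
Call such $w$ *regular*, and call all elements of $\Omega_1$ regular.

The *label* of $w\in\Omega_n$ consists of all the values $\rho_\tau(w)$, together with $\Phi(w)$ if $n=k$. The label is a Borel function with countable range.

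*Step 2: a perfect set carrying the labels.* Let $\operatorname{Inj}(n)$ be the set of nonempty injective sequences from $n$, and put $\Lambda_n=(2^\omega)^{\operatorname{Inj}(n)}$. For $u\in\Lambda_n$ and $t\in\operatorname{Inj}(n)$ of length $j$, define $u[t]\in\Omega_j$ by
$$u[t]_b=u_{t|b},$$
where $t|b$ is the subsequence of $t$ with positions in $b$. Then $u[t]|a=u[t|a]$. The map $u\mapsto u[t]$ is a coordinate projection, so it pulls small sets back to small sets.

We construct non-small Borel sets $E_n\subseteq\Lambda_n$, integers $m_1<m_2<\cdots$, and distinct nodes $s^n_0,\dots,s^n_{n-1}\in2^{m_n}$. Let $\pi_n:n+1\to n$ be the identity on $n$ and send $n$ to $p(n)$. We require:

* **(a)** $\xi(u_{\langle i\rangle})$ extends $s^n_i$ for all $u\in E_n$ and $i<n$.
* **(b)** For $u\in E_n$ and $t\in\operatorname{Inj}(n)$, the array $u[t]$ is regular, and its label $L_n(t)$ does not depend on $u$.
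* **(c)** $s^{n+1}_i$ extends $s^n_{\pi_n(i)}$, and $L_{n+1}(t)=L_n(\pi_n\circ t)$ whenever $\pi_n\circ t$ is injective.

For $n=1$, take $m_1=0$ and a non-small set on which the label is constant.

Suppose $E_n$ is given. Let $\iota_0:n\to n+1$ be the inclusion. Let $\iota_1$ agree with it except that $\iota_1(p(n))=n$. For $u\in\Lambda_{n+1}$ and $e<2$, define $u^e\in\Lambda_n$ by $u^e_t=u_{\iota_e\circ t}$. Put
$$E=\{u\in\Lambda_{n+1}:u^0,u^1\in E_n\}.$$
The arrays $u^0$ and $u^1$ share exactly the coordinates indexed by sequences omitting $p(n)$. For a non-small set of values of these shared coordinates, the section of $E_n$ is not small, and so neither is its square. By (S2), $E$ is not small.

For almost every $u\in E$, all the arrays $u[t]$ are regular. Since $\xi$ has small fibres, the points $\xi(u_{\langle i\rangle})$ are also almost always distinct. A countable partition now gives a non-small Borel $E_{n+1}\subseteq E$ on which the labels, a separating level $m_{n+1}>m_n$, and the nodes at that level are all fixed. This gives (a), (b) and the first part of (c).

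If $\pi_n\circ t$ is injective, then $t$ omits $n$ or $p(n)$. So $u[t]=u^e[\pi_n\circ t]$ for some $e<2$. This gives the rest of (c).

Put
$$P=\{y\in2^\omega:\text{for every }n\ge1,\ y\text{ extends some }s^n_i\}.$$
Since $p$ takes every value infinitely often, $P$ is perfect. Let $\bar y$ be a finite injective tuple from $P$. For large $n$, its entries extend distinct nodes $s^n_i$, whose indices form some $t\in\operatorname{Inj}(n)$. Define $L(\bar y)=L_n(t)$. By (c), this does not depend on $n$, and it is locally constant in $\bar y$. Denote its components by $\rho^*_\tau(\bar y)$ and, for $k$-tuples, $\Phi^*(\bar y)$.

*Step 3: descent.* By Blass's theorem, there are a skew perfect $P'\subseteq P$ and a map $\tau$ such that $\Phi^*(\bar y)=\tau(\text{type of }\bar y)$ for all injective $k$-tuples from $P'$. Choose distinct $y_0,y_1,\ldots\in P'$ with $\Delta(y_j,y_{p(j)})\ge j$ for $j>0$.

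Fix $j\ge1$. Choose $n$ so that $y_0,\dots,y_j$ extend distinct nodes at stage $n$, with index sequence $t$. Take any $u\in E_n$, and let $w=u[t]$. By (a), the points $x_i(w)$ have the same splitting nodes and lexicographic order as the points $y_i$. By (b), $\Phi(w|a)=\Phi^*((y_i)_{i\in a})$ for $a\in[j+1]^k$. Hence $w\in D^\tau_{j+1}$. Since $w$ is regular, (4.1) gives
$$0\le\rho^*_\tau(y_0,\dots,y_j)<\rho^*_\tau(y_0,\dots,y_{j-1}).$$
This holds for every $j\ge1$, which is impossible. ∎

## 5. Proof of Theorem C

A random array $(W_a)$, indexed by the finite subsets of $\omega$, is *contractable* if $(W_{q[a]})$ has the same law as $(W_a)$ for every strictly increasing $q:\omega\to\omega$. We use the following form of the Aldous–Hoover representation.

**Kallenberg's theorem** [5, Theorem 7.15]. A contractable array with values in a standard Borel space has the same law as an array of the form $\big(f_{|a|}((z_b)_{b\subseteq a})\big)_a$. Here the $f_n$ are Borel, and their arguments are listed using the increasing enumeration of $a$. The $z_b$, including $z_\emptyset$, are independent uniform random variables.

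We may take the $z_b$ to be uniform in $2^\omega$.

Let $\mu$ be the given measure on all subsets of $X\subseteq2^\omega$, and let $c:[X]^k\to l$. Define countably additive probability measures on all subsets of $X^n$ by iterated integration:
$$\mu_n(E)=\int\!\cdots\!\int 1_E(x_0,\dots,x_{n-1})\,d\mu(x_{n-1})\cdots d\mu(x_0).$$
The projection of $\mu_n$ onto an increasing subsequence of $j$ coordinates is $\mu_j$, because integration over an unused variable has no effect. No exchange of the order of integration is involved.

For a finite or infinite sequence $\bar x$ from $X$, let $W(\bar x)$ consist of $\bar x$ and the colours $c_a=c(\{x_i:i\in a\})$. Put $c_a=0$ if these entries are not distinct. The images of the $\mu_n$ under $W$ are consistent Borel measures on the compact spaces $(2^\omega)^n\times l^{[n]^k}$. By Kolmogorov's theorem they define a Borel probability measure $\nu$ on $\mathcal K$. It is contractable, when we place the points at singletons, the colours at $k$-sets, and a constant elsewhere.

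By Kallenberg's theorem, $\nu$ is the law of a system
$$x_i=\xi(z_\emptyset,z_{\{i\}}),\qquad c_a=\Phi(z_\emptyset,z|a),$$
with $\xi$ and $\Phi$ Borel. Since $\mu$ vanishes on points, $\nu(x_0=x_1)=0$. So for almost every $z_\emptyset$, the function $\xi(z_\emptyset,\cdot)$ has null fibres. By Theorem 6 and Fubini's theorem, the analytic set of reducible systems has $\nu$-measure one.

It remains to realize a reducible system by an actual sequence in $X$. Choose a compact set $C$ of reducible systems with $\nu(C)=\varepsilon>0$. Let $C_n$ be the set of $\bar x\in X^n$ such that $W(\bar x)$ is the restriction of a member of $C$. Then $\mu_n(C_n)\ge\varepsilon$ and $C_{n+1}\subseteq C_n\times X$. For $s\in X^j$, define the decreasing limit
$$f(s)=\lim_{n\to\infty}\mu_{n-j}\big(\{t:s^\frown t\in C_n\}\big).$$
We have $f(\emptyset)\ge\varepsilon$, and dominated convergence gives $f(s)=\int f(s^\frown x)\,d\mu(x)$. So we can recursively choose $\bar x\in X^\omega$ with $f(\bar x{\restriction}j)>0$ for all $j$.

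In particular, $\bar x{\restriction}j\in C_j$ for all $j$. Since $C$ is closed, $W(\bar x)\in C$. Thus $W(\bar x)$ is reducible, and $c$ takes at most $k!(k-1)!$ values on a crowded subset of $X$. ∎

## 6. Proof of Theorem D

We first put the supports of names into array form. The lemma below is a higher-dimensional $\Delta$-system lemma, of a kind going back to Todorčević and Shelah. See [7], and see [8] for a related application to Cohen reals. We prove the form we need.

Let $H$ be a set of ordinals of order type $\omega$. For $a=\{a_0<\dots<a_{k-1}\}$ and $I\subseteq k$, write $a[I]=\{a_i:i\in I\}$. A countable family $(F_n)$ of functions on $[H]^k$ is *canonical* if there are tags $j_n\in\omega$ and sets $I_n\subseteq k$ such that
$$F_n(a)=F_m(b)\iff(j_n,a[I_n])=(j_m,b[I_m]).$$
We use three elementary properties of canonical families.

* **(C1)** If $F_n(a)$ depends only on $\min a$, then $I_n\subseteq\{0\}$. To see this, compare two sets that share only their minimum. For the function $\min$ itself, $I_n=\{0\}$.
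* **(C2)** The family of all pairs $(F_n,F_m)$ is canonical. Use the set $I_n\cup I_m$, and a tag coding $j_n$, $j_m$ and the positions of $I_n$ and $I_m$ within their union.
* **(C3)** If the family contains $\min$, then the functions $d\mapsto F_n(d\setminus\{\max d\})$, together with $\max$, form a canonical family on $[H]^{k+1}$. Give $\max$ the tag of $\min$ and the set $\{k\}$. This works because every element of $H$ is a value of $\min$.

**Lemma 7.** Let $k\ge1$, and let $Z$ be a set of ordinals of size at least $\beth_k^+$. Given $F_n:[Z]^k\to S$ $(n<\omega)$ and $f:[Z]^k\to2^\omega$, there is $H\subseteq Z$ of order type $\omega$ such that $f$ is constant and $(F_n)$ is canonical on $[H]^k$.

*Proof.* For $k=1$, apply the $\Delta$-system lemma to $\mathfrak c^+$ of the countable sets $\{F_n(\alpha):n<\omega\}$. Then thin out so that the following do not depend on $\alpha$: the value $f(\alpha)$, the pattern of equalities among the $F_n(\alpha)$, and the partial function that records the values $F_n(\alpha)$ lying in the root. Let $j_n$ be the least $m$ with $F_m(\alpha)=F_n(\alpha)$. Let $I_n=\emptyset$ for root values and $I_n=\{0\}$ for the others.

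Now suppose the functions have arity $k+1$. Put $\mu=\beth_k$; we may assume $Z=(2^\mu)^+$. For large $\chi$, take $N\prec H(\chi)$ of size $2^\mu$, closed under $\mu$-sequences and containing the given objects. Fix $\delta\in Z$ above $N\cap Z$. Write $a\gamma$ for $a\cup\{\gamma\}$ when $\gamma>\max a$.

Choose an increasing sequence $(\gamma_\nu)_{\nu<\mu^+}$ in $N\cap Z$ as follows. Put $Z_\nu=\{\gamma_\eta:\eta<\nu\}$. For all $a,b\in[Z_\nu]^k$ and $n,m<\omega$, we require of $\gamma=\gamma_\nu$ that:

1. $f(a\gamma)=f(a\delta)$;
2. if $F_n(a\delta)\in N$, then $F_n(a\gamma)=F_n(a\delta)$;
3. if $F_n(a\delta)\notin N$, then $F_n(a\gamma)\ne F_m(d)$ for all $d\in[Z_\nu]^{k+1}$;
4. $F_n(a\gamma)=F_m(b\gamma)$ if and only if $F_n(a\delta)=F_m(b\delta)$.

Together with the requirement that $\gamma$ lie above $Z_\nu$, these amount to at most $\mu$ conditions on $\gamma$ with parameters in $N$. Their list belongs to $N$, and $\delta$ satisfies them. By elementarity, some $\gamma\in N$ does too.

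Let $Z'=\{\gamma_\nu:\nu<\mu^+\}$. Define $e:S\to S\times(Z'\cup\{*\})$ by
$$e(F_n(a\gamma))=(F_n(a\delta),\gamma)\quad\text{if }a\gamma\in[Z']^{k+1}\text{ and }F_n(a\delta)\notin N,$$
and put $e(s)=(s,*)$ for all other $s$. By (3), a value covered by the displayed clause determines $\gamma$. By (4), it follows that $e$ is well defined and injective.

For $a\in[Z']^k$, define
$$(A_n(a),B_n(a))=\begin{cases}e(F_n(a\delta))&\text{if }F_n(a\delta)\in N,\\ (F_n(a\delta),*)&\text{otherwise.}\end{cases}$$
Apply the induction hypothesis to $Z'$, the functions $A_n$, $B_n$ and $\min$, and a real coding both $f(a\delta)$ and $\{n:F_n(a\delta)\in N\}$. Let $H$ be the resulting set.

By (1), $f$ is constant on $[H]^{k+1}$. For each $n$, the function $e(F_n(a\gamma))$ on $[H]^{k+1}$ is either always $(A_n(a),B_n(a))$ or always $(A_n(a),\gamma)$. By (C3) and (C2), the family $(e\circ F_n)$ is canonical. Since $e$ is injective, $(F_n)$ is canonical too. ∎

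**Proof of Theorem D.** Let $g\in2^\lambda$ be Cohen or random generic over $V$. In $V[g]$, let $x_\alpha$ $(\alpha<\kappa)$ be distinct points of $X\subseteq2^\omega$, and let $c:[X]^k\to l$. Since $\kappa>\mathfrak c^V$, the cardinal $\lambda$ is uncountable.

Every name for a real is given by a Borel function of countably many coordinates. So there are families in $V$ of sequences $s_\alpha,s_a\in\lambda^\omega$ and of codes for Borel functions $\xi_\alpha,\Phi_a$, such that
$$x_\alpha=\xi_\alpha(g\circ s_\alpha),\qquad c(\{x_\alpha:\alpha\in a\})=\Phi_a(g\circ s_a)\quad(a\in[\kappa]^k).$$
In $V$, apply Lemma 7 to
$$F_{2n}(a)=s_{\min a}(n),\qquad F_{2n+1}(a)=s_a(n),$$
with $f(a)$ coding $(\xi_{\min a},\Phi_a)$. We obtain $H$, tags $j_n$ and sets $I_n$.

The assignment $(j_n,a[I_n])\mapsto F_n(a)$ is well defined and injective. As $\lambda$ is uncountable, it extends in $V$ to an injection $J:\omega\times[H]^{<\omega}\to\lambda$. Put $z_b(j)=g(J(j,b))$, and identify $H$ with $\omega$. Then $z=(z_b)_{b\ne\emptyset}\in\Omega_\omega$ is Cohen, respectively random, over $V'=V[z_\emptyset]$.

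The function $f$ is constant on $[H]^k$, and $I_{2n}\subseteq\{0\}$ by (C1). Hence there are Borel functions $\xi$ and $\Phi$, coded in $V'$, with
$$x_\alpha=\xi(z_{\{\alpha\}})\quad(\alpha\in H),\qquad c(\{x_\alpha:\alpha\in a\})=\Phi(z|a)\quad(a\in[H]^k).$$
In $V'$, every fibre of $\xi$ is small. Otherwise (S3) and genericity would make two of the $x_\alpha$ equal.

By Theorem 6 in $V'$, there is a Borel set with small complement all of whose members give reducible systems. This property of the Borel set is $\Pi^1_2$, so it persists to $V[g]$ by Shoenfield absoluteness. The generic array $z$ belongs to that set. Therefore $c$ takes at most $k!(k-1)!$ values on a crowded subset of $\{x_\alpha:\alpha\in H\}$. ∎

## 7. Remaining questions

The least value of $\mathfrak c$ compatible with the conjecture in all dimensions is exactly $\aleph_{\omega+1}$. For a single $k\ge3$, Theorem D and [10] show only that the least value compatible with $\mathsf G_k$ is one of $\aleph_{k-1}$, $\aleph_k$ and $\aleph_{k+1}$. We do not determine which. We also leave open whether $\mathsf G_3$ is consistent with Martin's axiom.
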